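# A short proof of Melikhov's theorem on the Bing sling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Melikhov proved that the Bing sling is not isotopic to a PL knot by an isotopy that extends to two-component links of linking number 1, nor through intersections of nested solid tori. We derive both results, and his stronger versions for 2.5-bordism and torsion knot modules, from one Seifert matrix identity. His rapid growth condition on the sling is not needed.

There are two supplements. His further version for boundary-link-like handlebodies rests on a lemma that we show to be false. And a variant of the sling is not isotopic to any PL knot, which answers a question of Rolfsen.

## 1. Results

A *knot* is an embedding $S^1\to S^3$, possibly wild. An *isotopy* is a homotopy through embeddings. Rolfsen [R] asked whether every knot is isotopic to a PL knot, and proposed Bing's sling [B] as a counterexample.

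**Bing slings.** The *stitch* is the following Fox–Artin tangle in $D^2\times[0,1]$. It has endpoints 1, 2, 3 in a row at each end. A *hook* runs from bottom 2 to bottom 1, a *through strand* from bottom 3 to top 2, and an *eye* from top 1 to top 3. There are three crossings: the eye passes under the hook, then over the hook, then under the through strand.

Let $P_r$ be the closure of $r$ stitches in the standard solid torus $T_1=D^2\times S^1\subset S^3$. Then $P_1$ is the "fake Mazur curve" of [M1], up to mirror image. (Mirroring only replaces $t$ by $t^{-1}$ below.)

Put $K_1=P_{r_1}$. Let $T_{i+1}\subset\operatorname{int}T_i$ be a regular neighbourhood of $K_i$. Identify it with $T_1$, preserving orientations and preferred longitudes, and let $K_{i+1}\subset T_{i+1}$ correspond to $P_{r_{i+1}}$. If the $K_i$ converge uniformly to a knot $\mathcal B$ with image $\bigcap T_i$, we call $\mathcal B$ a *Bing sling*.

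**The theorem.** For a knot $\mathcal K$ let $G=\pi_1(S^3\setminus\mathcal K)$. The *knot module* is $G'/G''$, a module over $\Lambda=\mathbb Z[t^{\pm1}]$. Let $G_{\rm tor}\supset G''$ be the preimage in $G'$ of its torsion submodule. A *linking loop* is a map $S^1\to S^3\setminus\mathcal K$ having linking number 1 with $\mathcal K$.

**Theorem 1.** *Let $\mathcal K_s$, $0\le s\le1$, be an isotopy starting at a Bing sling with $\sum 1/r_i<\infty$. Then $\mathcal K_1$ is not PL in either of the following cases.*

*(a) The interval $[0,1]$ can be cut into finitely many closed intervals, each carrying a continuous family of linking loops of $\mathcal K_s$, so that at each cut point the two loops are conjugate in $G/[G',G_{\rm tor}]$.*

*(b) The knot module of $\mathcal K_s$ is torsion for a dense set of $s$. This holds if these $\mathcal K_s$ are intersections of nested PL solid tori.*

**Previous work.** Theorem 1 is due to Melikhov [M1], who assumes $r_{i+1}\ge(r_i^2+3r_i)^2$. Part (a) contains his Theorems A, A′, C and D, with the refinement in his Remark 1.3. Part (b) contains his Theorem B and Corollary 16.3.

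His is the only earlier proof I know. It depends on two companion papers. One extends coloured finite type invariants to wild links [M2]. The other develops a two-variable Conway polynomial and expresses certain coefficients by generalized Cochran invariants [M3]. The proof also uses splicing and branched covering formulas for the Conway potential function, and separate arguments for homotopies and for jumps of the linking loop.

**What is new.** I keep Melikhov's strategy: a power series that is rational for PL links is irrational for the sling. Here a single identity, Proposition 3, gives the extension to wild knots, the isotopy invariance, and the behaviour under homotopies and jumps. The computation for the sling is one $3\times3$ determinant, and irrationality follows from poles at roots of unity. The whole proof is §§2–5. It uses no result of [M1], [M2] or [M3].

**A claim I do not prove.** Theorem F of [M1] replaces the solid tori in (b) by "boundary-link-like" handlebodies. It is deduced there from (b) and a lemma, and §6 gives a counterexample to that lemma. I prove Theorem F only under an extra hypothesis. As stated, it appears to be open.

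For other sequences $r_i$, no condition on the isotopy is needed at all (§7).

**Theorem 2.** *There are Bing slings for which the multiplicities $\#\{i:r_i=r\}$ are unbounded. No such sling is isotopic to a PL knot.*

As far as I know, these are the first knots shown not to be isotopic to the unknot. Melikhov's slings have distinct $r_i$, so Theorem 2 does not cover them.

## 2. The invariant

Roman letters $K,Q$ denote PL knots, and a *linking knot* is a PL embedded linking loop. Put $\mathbb F=\mathbb Q(t)$ and $w=1-t$. Let $\mathcal O\subset\mathbb Q[[w]]$ be the ring of rational functions regular at $t=1$.

For a space $Z$ mapped to a knot complement, $\tilde Z$ is the induced infinite cyclic cover, and $H_*(Z;\mathbb F)=H_*(\tilde Z)\otimes_\Lambda\mathbb F$. A circle with linking number 1 is $\mathbb F$-acyclic. We write $\doteq$ for equality up to a unit, and use three classical facts.

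**(F1)** Let $X=S^3\setminus K$. Then $H_2(\tilde X)=0$, the Alexander polynomial $\Delta_K$ annihilates $H_1(\tilde X)$, and $\Delta_K(1)=\pm1$. So $X$ is $\mathbb F$-acyclic. Two 1-cycles $a,b$ in $\tilde X$ with disjoint projections have an equivariant linking number [KY, C]
$$\lambda_K(a,b)=\frac1p\sum_k(\sigma\cdot t^kb)\,t^k\in\mathcal O,\qquad \partial\sigma=pa,\quad 0\ne p\in\Lambda .$$
It is independent of $\sigma$ and $p$, linear in $a$, and Hermitian.

**(F2)** (Torres [T].) If $Q,Q'$ are disjoint linking knots of $K$ and $l=\operatorname{lk}(Q,Q')$, then
$$\Delta_{Q,K}(1,t)\doteq\Delta_K(t),\qquad \Delta_{Q,Q',K}(x,1,t)\doteq(x^lt-1)\,\Delta_{Q,K}(x,t).$$

**(F3)** Let $L$ be a link properly containing $K$, and substitute powers of $x$ for the variables of the other components. Then $\Delta_L$ becomes the order of the twisted homology $H_1(S^3\setminus L;\mathbb F[x^{\pm1}])$. Indeed, delete from the Wirtinger Fox matrix one redundant row and the column of a meridian of $K$. The remaining square matrix has determinant $\doteq(t-1)\Delta_L$, and it presents $H_1$ once $t-1$ is inverted.

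For $g\in\mathbb F[x^{\pm1}]$ with $g(1)\ne0$, put $Dg=g'(1)/g(1)$. The operator $D$ turns products into sums and units into integers. Write $\sim$ for equality up to an additive constant in $\mathbb Q$. For a linking knot $Q$ of $K$, define $c(Q,K)$ by
$$c(Q,K)\in w\mathcal O,\qquad c(Q,K)\sim D\Delta_{Q,K}.$$
This makes sense by (F2). It plays the role of Melikhov's series $C_L$.

If $Q$ is a meridian of $K$, then $\Delta_{Q,K}\doteq\Delta_K(t)$, so $c(Q,K)=0$. In general (F3) gives
$$c(Q,K)\sim\sum_\xi\frac1{1-\xi},\tag{1}$$
summed over the eigenvalues of $x$ on $A(Q,K)=H_1(S^3\setminus(Q\cup K);\mathbb F[x^{\pm1}])$.

## 3. The key identity

Let $K,K'$ be homologous knots in a compact connected polyhedron $Y\subset S^3$, and put $W=S^3\setminus Y$. Then $H_2(W)=0$, and the two knots induce the same cover $\tilde W$. If $a$ bounds in $\tilde W$, the same chain computes $\lambda_K(a,b)$ and $\lambda_{K'}(a,b)$. Hence
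$$\delta=\lambda_K-\lambda_{K'}$$
is a well-defined Hermitian form on the *homology* $H_1(\tilde W)$, with values in $\mathcal O$.

Let $Q,Q'\subset W$ be linking knots. A *cobordism* between them is a map to $W$ of a compact connected oriented surface $F$ whose two boundary circles go to $Q$ and $-Q'$. If $F$ has genus $g$, then $\dim H_1(F;\mathbb F)=-\chi(F)=2g$.

Choose loops forming a basis of $H_1(F)/\langle Q\rangle$, and multiply them by powers of $Q$ to make their linking numbers zero. Let $e_1,\dots,e_{2g}$ be their lifts, and $J$ their equivariant intersection matrix. At $t=1$ this is the ordinary intersection matrix, of determinant 1. So the $e_i$ form a basis of $H_1(F;\mathbb F)$, and $J^{-1}$ has entries in $\mathcal O$. Put
$$\operatorname{tr}_F\delta=\operatorname{tr}\big(J^{-1}\,[\delta(e_i,e_j)]\big).$$
Any basis over $\mathbb F$ gives the same value. A *Lagrangian* is a half-dimensional subspace on which the intersection form vanishes.

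**(∗)** *If the kernel of $H_1(F;\mathbb F)\to H_1(W;\mathbb F)$ contains a Lagrangian, then $\operatorname{tr}_F\delta=0$.*

To see this, use a basis whose first half spans the Lagrangian. The lower right block of $J^{-1}$ is then zero, and the matrix of $\delta$ is zero outside that block.

**Proposition 3.** *For every cobordism $F$ between $Q$ and $Q'$ in $W$,*
$$\big[c(Q,K)-c(Q',K)\big]-\big[c(Q,K')-c(Q',K')\big]\sim\pm\operatorname{tr}_F\delta .$$

*Proof.* After a small isotopy, $Q$ and $Q'$ are disjoint.

First suppose that $F$ is embedded. We repeat Seifert's computation in $X=S^3\setminus K$, with coefficients in $\mathbb F$. Since $X$ is acyclic,
$$H_1(X\setminus F;\mathbb F)\cong H_2(X,X\setminus F;\mathbb F).$$
By Poincaré–Lefschetz duality, $\lambda_K$ therefore pairs this space nonsingularly with $H_1(F;\mathbb F)$.

Cut $X\setminus(Q\cup Q')$ along $F$ and form the associated cyclic cover. The meridians of $Q$ and $Q'$ act on it by $x$ and $x^{-1}$. Since $H_0(F;\mathbb F)=0$, the Mayer–Vietoris sequence presents its first homology by $xV^+-V^-$. Here $V^\pm=[\lambda_K(e_i^\pm,e_j)]$, and $e_i^\pm$ are the two push-offs of $e_i$. As usual $V^+-V^-=\pm J$, with a sign depending only on conventions.

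Write $\Delta=\Delta_{Q,Q',K}$. By (F3), $\Delta(x,x^{-1},t)\doteq\det(xV^+-V^-)$. By the chain rule,
$$D\Delta(x,x^{-1},t)=D\Delta(x,1,t)-D\Delta(1,x,t).$$
Apply (F2) to both terms on the right. The contributions of $x^lt-1$ cancel, so
$$c(Q,K)-c(Q',K)\sim D\det(xV^+-V^-)=\pm\operatorname{tr}(J^{-1}V^+).$$
(This takes the place of the main theorem of [M3].) Subtracting the same formula for $K'$ proves the embedded case.

Now let $F$ be arbitrary. The link $Q\cup-Q'$ is null-homologous in $W$, so it bounds an embedded cobordism $F_0\subset W$. Form the closed surface $\Sigma=F\cup-F_0$. The gluing circles are acyclic, so $H_1(\Sigma;\mathbb F)$ is the orthogonal sum of the homologies of the two pieces. Thus
$$\operatorname{tr}_\Sigma\delta=\operatorname{tr}_F\delta-\operatorname{tr}_{F_0}\delta .$$
Since the bordism group $\Omega_2(W)=H_2(W)$ vanishes, $\Sigma\to W$ extends over a compact oriented 3-manifold $M$. By duality ("half lives, half dies"), the kernel of $H_1(\Sigma;\mathbb F)\to H_1(M;\mathbb F)$ is a Lagrangian. So $\operatorname{tr}_\Sigma\delta=0$, as in (∗). ∎

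## 4. Wild knots

**Lemma 4.** *Let $Q$ be a linking knot of $\mathcal K$, and let $n\ge1$. Then $c(Q,K)\bmod w^n$ is the same for all PL knots $K$ sufficiently $C^0$-close to $\mathcal K$.*

*Proof.* We use nested balls, an idea from [MR]. Work in $\mathbb R^3$ with the sup norm. Choose $\rho_0<\frac12\operatorname{dist}(Q,\mathcal K)$. Then choose $\rho_{j+1}<\rho_j$ so small that the points of $\mathcal K$ within $2\rho_{j+1}$ of any given one lie on a subarc of diameter less than $\rho_j/2$. Put $\varepsilon=\rho_{n+1}/4$.

Let $k\colon S^1\to\mathbb R^3$ be $\varepsilon$-close to $\mathcal K$, and let $B_j$ be the closed ball of radius $\rho_j$ about a point $p\in k(S^1)$. Then $B_0$ misses $Q$, and there are arcs $I_j\subset S^1$ with
$$k^{-1}(B_{j+1})\subset I_j\subset k^{-1}(B_j),\qquad 0\le j\le n.$$

Any two PL knots $\varepsilon$-close to $\mathcal K$ are joined by a generic homotopy that stays $\varepsilon$-close. So it suffices to compare the two resolutions $K,K'$ of such a PL map $k$ with one double point $p$.

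Put $Y_j=k(S^1)\cup B_j$ and $W_j=S^3\setminus Y_j$. We have $H_1(Y_j)=H_1(S^1,k^{-1}B_j)$. So $H_1(Y_{j+1})\to H_1(Y_j)$ factors through $H_1(S^1,I_j)=\mathbb Z$, and its image consists of multiples of $[K]$. By Alexander duality, a 1-cycle in $W_j$ having zero linking number with $K$ bounds in $W_{j+1}$. The exact sequence
$$H_1(\tilde W_{j+1})\xrightarrow{\ w\ }H_1(\tilde W_{j+1})\to H_1(W_{j+1})$$
now shows that $H_1(\tilde W_j)$ maps into $wH_1(\tilde W_{j+1})$.

Let $Q'\subset W_0$ be a common meridian of $K$ and $K'$, so that $c(Q',K)=c(Q',K')=0$. The cycle $Q-Q'$ bounds a cobordism $F$ in $W_1$, whose classes $e_i$ are divisible by $w^n$ in $H_1(\tilde W_{n+1})$. Proposition 3 with $Y=Y_{n+1}$ gives
$$c(Q,K)-c(Q,K')\sim\pm\operatorname{tr}_F\delta\in w^n\mathcal O .$$
Both sides vanish at $w=0$, so they are equal. ∎

We can therefore define
$$c(Q,\mathcal K)=\lim_{K\to\mathcal K}c(Q,K)\in\mathbb Q[[w]].$$
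Each coefficient is a locally constant function of $\mathcal K$. Hence **$c(Q,\mathcal K)$ is constant along isotopies of $\mathcal K$ that miss $Q$.**

**Lemma 5.** *Let $Q,Q'$ be linking knots of $\mathcal K$. Suppose that they are conjugate in $G/[G',G_{\rm tor}]$, or that the knot module of $\mathcal K$ is torsion. Then $c(Q,\mathcal K)-c(Q',\mathcal K)$ is a rational function.*

*Proof.* We first find a cobordism $F$ in $S^3\setminus\mathcal K$ with a Lagrangian that dies in $H_1(S^3\setminus\mathcal K;\mathbb F)$.

In the first case, $Q'$ is conjugate in $G$ to $Q\prod_{i=1}^g[a_i,b_i]^{\pm1}$, with $a_i\in G'$ and $b_i\in G_{\rm tor}$. This relation defines a cobordism of genus $g$. The $b_i$ are disjoint simple closed curves on it, one on each handle, and their lifts span the required Lagrangian. In the second case $H_1(S^3\setminus\mathcal K;\mathbb F)=0$. We take any cobordism, and all of $H_1(F;\mathbb F)$ dies, which serves equally well.

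Homology has compact supports. So these classes already die in $W=S^3\setminus Y$, for a small connected polyhedral neighbourhood $Y$ of $\mathcal K$. Thus $\operatorname{tr}_F\delta=0$ for all $K,K'$ close to $\mathcal K$. By Proposition 3, the rational function $c(Q,K)-c(Q',K)$ is the same for all such $K$, so it equals its limit. ∎

## 5. Proof of Theorem 1

Let $Q_0$ be the core of the solid torus complementary to $T_1$. Put $v=1-t^{-1}=w/(w-1)$.

**Lemma 6.** *The action of $x$ on $A(Q_0,K_i)$ is diagonalizable, with eigenvalues $w^{r_j}$ and $v^{-r_j}$ for $1\le j\le i$.*

*Proof.* Let $U$ be the complement of the infinite chain of stitches in $D^2\times\mathbb R$. Let $a_n,b_n$ be the Wirtinger generators of strands 1 and 3 at height $n$. Strand 2 is then $b_{n-1}$. Let $u_n$ be the middle arc of the eye just above height $n$. The three crossings give
$$a_{n+1}=a_nu_na_n^{-1},\qquad b_{n+1}=b_nu_nb_n^{-1},\qquad b_{n-1}=u_na_nu_n^{-1}.\tag{2}$$
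Let $\ell\subset\partial D^2\times\mathbb R$ be the base line, and let $y$ be the shift by one stitch. By Fox calculus, $H_1(U,\ell;\mathbb F)$ has order
$$\det\begin{pmatrix}y-w&0&-t\\0&y-w&-t\\-t&y^{-1}&-w\end{pmatrix}=(1-y)(y-w)(w+ty^{-1}).$$
The factor $1-y$ accounts for the quotient $H_0(\ell;\mathbb F)$. So $H_1(U;\mathbb F)$ is two-dimensional, and $y$ has the distinct eigenvalues $w$ and $-t/w=v^{-1}$.

The complement of $Q_0\cup K_i$ deformation retracts to the union of the pieces $\overline{T_j\setminus T_{j+1}}$, $j\le i$. They meet along acyclic tori, so $A(Q_0,K_i)$ is the direct sum of their homologies. Since longitudes are preferred, the $j$th summand is $H_1(U;\mathbb F)$ with $x=y^{r_j}$. ∎

**Lemma 7.** *If $\sum1/r_i<\infty$, then $c(Q_0,\mathcal B)$ is not rational.*

*Proof.* By (1) and Lemma 6,
$$c(Q_0,\mathcal B)=f(w)-f\Big(\frac w{w-1}\Big),\qquad f(z)=\sum_i\frac{z^{r_i}}{1-z^{r_i}} .$$
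For $|z|=\rho<1$ we have $(1-\rho)\,|z^r/(1-z^r)|\le1/r$. So $f$ is holomorphic in the unit disc. If $\zeta^{r_k}=1$ for some $k$, dominated convergence gives
$$\lim_{\rho\to1^-}(1-\rho)f(\rho\zeta)=\sum_{i:\ \zeta^{r_i}=1}\frac1{r_i}>0 .$$
On the other hand, $f(w/(w-1))$ is holomorphic on the half-plane $\operatorname{Re}w<\frac12$. If $c(Q_0,\mathcal B)$ were rational, it would therefore have a pole at every such $\zeta$ with $\operatorname{Re}\zeta<\frac12$. There are infinitely many of these. ∎

*Proof of Theorem 1.* Suppose that a knot is an intersection of nested PL solid tori. Its complement is an increasing union of PL knot complements, almost all of which contain a given linking loop. So its knot module is a direct limit of modules of PL knots, and is torsion. This proves the last sentence of (b), and it applies to $\mathcal B$.

Call a linking loop of $\mathcal K$ *rational* if $c(Q,\mathcal K)$ is rational for a PL knot $Q$ homotopic to it in $S^3\setminus\mathcal K$. By Lemma 5, the choice of $Q$ does not matter. Every linking loop of a PL knot is rational. By Lemmas 5 and 7, no linking loop of $\mathcal B$ is rational.

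(a) Along a continuous family of linking loops, one fixed $Q$ represents the loop for all $s$ near a given time, and $c(Q,\mathcal K_s)$ is constant there. So irrationality persists along each interval. By Lemma 5 it persists across the cut points.

(b) A linking knot of $\mathcal K_s$ remains one at nearby times. By compactness we can cut $[0,1]$, at points of the dense set, into finitely many intervals that each have a fixed linking knot. Irrationality persists as in (a).

In both cases $\mathcal K_1$ has an irrational linking loop, so it is not PL. ∎

## 6. Supplement: boundary-link-like handlebodies

A genus $g$ handlebody $V\subset S^3$ with exterior $W$ is *boundary-link-like* if there is a homomorphism from $\pi_1W$ to the free group $\mathrm{Fr}_g$ that is surjective on $\pi_1\partial W$. Corollary 18.2 of [M1] asserts that a knot which is a nested intersection of such handlebodies has torsion knot module. Fox's "remarkable simple closed curve" [F] is a counterexample.

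Take the chain of stitches in $D^2\times[1,\infty)\subset\mathbb R^3$, with a vertical ray beside it. Below height 1, join the ray to endpoint 2. Join endpoints 1 and 3 by an arc passing once over that connection. Adding $\infty$ gives a knot $\mathcal F$.

Exhaust $\mathbb R^3$ by boxes with top faces at heights $n$, each meeting $\mathcal F$ in two arcs. Let $V_n$ be the closed outside of the $n$th box, together with thin tubes around these arcs. The $V_n$ are nested genus 2 handlebodies with intersection $\mathcal F$. Let $W_n$ be their exteriors.

The group $\pi_1W_1$ is free on $b_0$ and $b_1=a_1$. By induction, (2) gives $a_n=b_n$ and reduces to
$$b_nb_{n-1}b_n^{-1}=b_{n+1}b_nb_{n+1}^{-1}.$$
Each such relation eliminates $b_{n-1}$. So $\pi_1W_n$ is free on $b_{n-1}$ and $b_n$, which lie on $\partial W_n$. Hence $V_n$ is boundary-link-like.

But $H_1(\tilde W_n)$ is free over $\Lambda$ on the class $e_n$ of $b_nb_{n-1}^{-1}$, and the relation says $-te_n=we_{n+1}$. The knot module of $\mathcal F$ is therefore $\Lambda[w^{-1}]$, which is not torsion.

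The gap is in the proof of [M1, Theorem 18.1]. An intersection of surfaces $F_0\cap\Sigma_n$ is treated there as a closed curve, although $\partial F_0$ may meet $\Sigma_n$.

**A repair.** The assertion holds if each $\pi_1W_{n-1}$ has cyclic image in the free group of $V_n$, as is automatic in genus 1. Indeed, $H_2(W_n)=0$ implies $H_2(W_n;\mathbb F)=0$. For large $n$, the Euler characteristic then gives $\dim H_1(W_n;\mathbb F)=g-1$, so the surjection onto $H_1(\mathrm{Fr}_g;\mathbb F)$ is an isomorphism. The cyclic image is $\mathbb F$-acyclic, so $H_1(W_{n-1};\mathbb F)\to H_1(W_n;\mathbb F)$ is zero. Thus the knot module is torsion, and Theorem 1(b) applies.

## 7. Supplement: proof of Theorem 2

Instead of summing over the eigenvalues in (1), we track their multiplicities.

**Existence.** A run of $m$ stages with the same $r$ can be taken to be the preimage of a fixed run of $m$ stages with $r=1$, under the $r$-fold cover $T_1\to T_1$. (Preferred longitudes lift to preferred longitudes.) If the solid torus containing the run is thin and $r$ is large, all $m$ knots are as $C^0$-close to its core as we wish. Use such runs for $m=1,2,\dots$. A sufficiently rapidly converging sequence of embeddings has an embedding as its limit [DV, Proposition 2.2.2]. So we obtain a sling with unbounded multiplicities.

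**The invariant.** Let $R=\mathbb Q[[w]]$ and $0\ne\xi\in wR$. A *frame* for $\mathcal K$ is a compact PL manifold neighbourhood $N$, with a map $\theta\colon N\to\mathbb R/\mathbb Z$ of degree 1 on $\mathcal K$. Frames exist because the circle is an ANR.

The map $\theta$ and the linking number define a $\mathbb Z^2$-cover of $N\setminus\mathcal K$, with deck transformations $x,t$. On it $\theta$ lifts to a real function, which $x$ increases by 1 and $t$ preserves. Consider the singular cochains $\phi$ on this cover, with values in $\mathbb Q((w))$, such that:

- $\phi(x\sigma)=\xi\phi(\sigma)$ and $\phi(t\sigma)=t\phi(\sigma)$;
- $\phi$ is *bounded* on the simplices in $\{\theta>0\}$, meaning that its values there lie in some $w^{-m}R$.

Call their cohomology $H^*_\xi$, and put $d_\xi(N,\mathcal K)=\dim H^1_\xi(N\setminus\mathcal K)\le\infty$.

Replacing $\{\theta>0\}$ by $\{\theta>h\}$ changes nothing. So boundedness is preserved by equivariant integral chain maps and chain homotopies that move $\theta$ by a bounded amount. In particular, only the homotopy class of $\theta$ matters. The usual proofs give exact sequences of pairs, excision, and invariance under homotopies that move $\theta$ boundedly. For finite polyhedral pairs, $H^*_\xi$ is ordinary twisted cohomology.

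**Step 1. Changing the frame changes $d_\xi$ by at most a constant independent of $\xi$.**

Two frames contain a third in their interiors, on which their maps are homotopic. For $N'\subset\operatorname{int}N$, excision identifies $H^*_\xi(N\setminus\mathcal K,N'\setminus\mathcal K)$ with the twisted cohomology of $(\overline{N\setminus N'},\partial N')$. Its dimension is at most the number of simplices in a triangulation of this pair.

**Step 2. $d_\xi(N,\mathcal K_s)$ is constant along an isotopy in $\operatorname{int}N$.**

It suffices to work near a time $s_0$. Choose $n$ with $w^n/\xi\in wR$, and put $\varepsilon=1/(2n)$. By Tietze's theorem, we can homotope $\theta$ so that $\theta\circ\mathcal K_{s_0}=\mathrm{id}$. Take any $a<b$ so near $s_0$ that $\theta\circ\mathcal K_s$ is $\varepsilon$-close to the identity for $s\in[a,b]$.

Extend the isotopy from $[a,b]$ to $\mathbb R$, keeping it constant on both sides. Let $Z\subset N\times\mathbb R$ be the complement of its trace, and $Z_-$ the part where $s<a$. The linking class extends over $Z$ by Alexander duality. We show that $H^*_\xi(Z,Z_-)=0$. Together with the symmetric statement for $s>b$, this gives $d_\xi(N,\mathcal K_a)=d_\xi(N,\mathcal K_b)$.

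First pass to the cyclic cover of $N\times\mathbb R$ defined by $\theta$. Let $O_h$ be the subset $\{\theta>h\}$. Let $S\cong\mathbb R\times[a,\infty)$ be the part of the lifted trace where $s\ge a$. Let $C_h$ be the rational singular chain complex of the part of the lifted pair $(Z,Z_-)$ in $O_h$.

The inclusion $O_h\cap\{s<a\}\subset O_h$ is a homotopy equivalence. So excision and Alexander duality give natural isomorphisms
$$H_j(C_h)\cong H_{j+1}(O_h,O_h\setminus S)\cong H_c^{3-j}(O_h\cap S).$$
The inclusion $O_{h+2\varepsilon}\cap S\subset O_h\cap S$ factors through the open subset $(h+\varepsilon,\infty)\times[a,\infty)$ of $S$, whose compactly supported cohomology vanishes. So $C_{h+2\varepsilon}\to C_h$ is zero on homology. Being a map of complexes over a field, it is null-homotopic.

The corresponding complexes $\tilde C_h$ of the $\mathbb Z^2$-cover are free over $\mathbb Q[t^{\pm1}]$, with $\tilde C_h/w\tilde C_h=C_h$. Lift the null-homotopy, as in [COT, §2]. This shows that $\tilde C_{h+2\varepsilon}\to\tilde C_h$ is homotopic to $w$ times a chain map. Composing $n$ such inclusions, we find that $x\colon\tilde C_0\to\tilde C_0$ is homotopic to $w^nE$ for some chain map $E$.

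Put $M=\operatorname{Hom}_{\mathbb Q[t^{\pm1}]}(\tilde C_0,R)[w^{-1}]$. The kernel of $\xi-x^*\colon M\to M$ is the complex computing $H^*_\xi(Z,Z_-)$. This map is onto: solve $\phi(x\sigma)=\xi\phi(\sigma)-\psi(\sigma)$ recursively along each $x$-orbit, starting with $0$ on its first simplex in $\{\theta>0\}$. It is also homotopic to
$$\xi\big(1-(w^n/\xi)E^*\big),$$
which is invertible by a $w$-adically convergent geometric series. Hence its kernel is acyclic.

**Step 3. Conclusion.**

For a PL knot with a tubular frame, $d_\xi=0$, because a torus is acyclic when $t\neq1$. Any isotopy is covered by finitely many frames, chosen independently of $\xi$. By Steps 1 and 2, a knot isotopic to a PL knot therefore has $\sup_\xi d_\xi<\infty$ in every frame.

For a sling take $N=T_1$. The compact manifold $\overline{T_1\setminus T_{i+1}}$ is a retract of $T_1\setminus\mathcal B$. To see this, map $T_{i+1}\setminus\mathcal B$ to $\partial T_{i+1}=\partial D^2\times S^1$. For the first coordinate use a map representing the linking class, which can be chosen standard on the boundary since the longitude is preferred. For the second use the projection $T_{i+1}\to S^1$.

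This retraction respects the covers and moves $\theta$ boundedly. So the twisted $H^1$ of $\overline{T_1\setminus T_{i+1}}$ embeds in $H^1_\xi(T_1\setminus\mathcal B)$. Lemma 6 and universal coefficients now give
$$d_{w^r}(T_1,\mathcal B)\ge\#\{j\le i:r_j=r\}\qquad\text{for all } i,r.$$
The right side is unbounded, so $\mathcal B$ is not isotopic to a PL knot. ∎
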